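\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\D}{\mathbf D}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wk}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Optimal threshold for the 4D Anderson Hamiltonian]{Optimal coupling threshold for the white noise Anderson Hamiltonian on the four-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

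\begin{abstract}
We consider the Schr\"odinger operator on $\T^4$ whose potential is white noise, mollified at scale $\eps$ and multiplied by $\lambda|\log\eps|^{-1/2}$. This model is scaling critical. The perturbative analysis of Gabriel and Rosati (2026) points to a Gaussian limit for $\lambda<\sqrt2\,\pi$, and Deng and Shen (2026) established this limit for sufficiently small $\lambda$. We prove that the bottom of the spectrum has a phase transition at the smaller value $\lambda_c=2\pi/\sqrt3$, which comes from the sharp Sobolev inequality. For every $\lambda<\lambda_c$, the ground state is delocalized, the eigenvalue gaps converge to explicit limits, and the renormalized Green function has Gaussian fluctuations. For $\lambda>\lambda_c$, the ground state localizes and every semibounded renormalization has a trivial limit.

We also decide the case $\lambda=\lambda_c$. A second order effect near the manifold of Sobolev optimizers places it in the localized phase.
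\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Anderson Hamiltonian in the critical dimension}

In this paper, we study the bottom of the spectrum of the Schr\"odinger operator with a white noise potential $\xi$ on $\T^4=(\R/\Z)^4$. Fix a smooth radial probability density $\rho$ supported in the unit ball, and let $\rho_\eps=\eps^{-4}\rho(\cdot/\eps)$. Given $\lambda>0$, set
\begin{equation}\label{H}
H=-\Delta-\gamma\,\rho_\eps*\xi,\qquad \gamma=\lambda\ell^{-1/2},\qquad \ell=|\log\eps|.
\end{equation}
We denote the eigenvalues of $H$ by $E_0<E_1\le\cdots$ and its positive $L^2$-normalized ground state by $\psi$. Our goal is to find the exact range of $\lambda$ in which $H$, shifted by a constant so that it stays bounded below, has a non-trivial limit as $\eps\to0$.

Let us recall what is known. In dimensions two and three, the renormalized operator exists at any fixed coupling; see Allez and Chouk \cite{AC}, Labb\'e \cite{La}, and Matsuda and van Zuijlen \cite{MZ}. The tail of its lowest eigenvalue is governed by a sharp Gagliardo--Nirenberg inequality \cite{CZ,HsL}, in agreement with the instanton calculations in \cite{Ca,BP}. See \cite{Su} for such calculations near dimension four.

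In dimension four, white noise scales like the Laplacian, and the theories of subcritical singular equations do not apply. Gabriel and Rosati \cite{GR} analyzed the perturbative expansion of the Green function of \eqref{H}. They found Gaussian fluctuations with effective variance $(1-\lambda^2/2\pi^2)^{-1}$, and they expect a phase transition where it diverges. Deng and Shen \cite{DS} proved the Gaussian limit for the Green function itself when $\lambda$ is sufficiently small, by expanding to order $|\log\eps|$. To our knowledge, the behavior of the operator beyond small $\lambda$ has remained open.

Let $S=8\pi/\sqrt6$ be the best constant in the Sobolev inequality $S\|u\|_{L^4}^2\le\|\nabla u\|_{L^2}^2$ on $\R^4$, and define
\[
\lambda_c=\frac S{\sqrt8}=\frac{2\pi}{\sqrt3},\qquad
\kappa=\Big(1-\frac{\lambda^2}{2\pi^2}\Big)^{1/4}.
\]
Let $0=\mu_0<\mu_1\le\cdots$ be the eigenvalues of $-\Delta$ on $\T^4$, and let $G=(1-\Delta)^{-1}$.

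\begin{theorem}\label{THM1}
Let $0<\lambda<\lambda_c$, and let $\bar E_\eps$ be a median of $E_0$. The following hold as $\eps\to0$.
\begin{itemize}
\item[(i)] \textup{(spectrum)} For each $j$, $E_j-E_0\to\kappa\mu_j$ in probability. Moreover, $\gamma^{-1}(E_0-\bar E_\eps)$ converges in law to $N(0,\kappa^{-2})$.
\item[(ii)] \textup{(ground state)} We have $\int\psi^4\to\kappa^{-4}$ in probability. For each $x$, $\log\psi(x)$ converges in law to $N(\log\kappa,-\log\kappa)$.
\item[(iii)] \textup{(Green function)} With probability tending to one, $H-\bar E_\eps+\kappa\ge\kappa/2$. Its inverse $G_\eps$ converges weakly to $G$ in probability. There are deterministic operators $\bar G_\eps$ such that, jointly for finitely many pairs of smooth functions $f,f'$,
\[
\gamma^{-1}\langle f,(G_\eps-\bar G_\eps)f'\rangle\longrightarrow
\Big(1-\frac{\lambda^2}{2\pi^2}\Big)^{-1/2}\langle\xi,Gf\cdot Gf'\rangle\quad\text{in law}.
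\]
\end{itemize}
\end{theorem}

The value of $\lambda_c$ has a simple heuristic explanation. A potential $V$ can bind a particle in $\R^4$ only if $\|V\|_{L^2}>S$. The noise produces such a well at a given place with probability about $e^{-S^2/2\gamma^2}=\eps^{S^2/2\lambda^2}$, and there are about $\eps^{-4}$ places for a microscopic well. The difficulty is that wells of every size between $\eps$ and $1$ compete, and the effective coupling grows with the size.

Our use of a sharp inequality to locate the threshold follows the work of Oh, Sosoe, and Tolomeo \cite{OST} on another scale-invariant Gaussian problem, the mass-critical focusing Gibbs measure of \cite{LRS}. Bourgain \cite{Bo} had constructed that measure for small mass. The optimal threshold is reached in \cite{OST} by isolating the scale at which the field is large. Finer scales are handled by estimates whose constants do not matter, and the sharp Gagliardo--Nirenberg--Sobolev inequality is applied to what remains. Here the finer scales also renormalize the coupling, and we have to compute this effect exactly. The proof has three steps.
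\begin{enumerate}
\item We assume a Muckenhoupt bound on $\psi$ with an arbitrary constant $M$. Normalized local averages of $\psi$ are then $O(\gamma)$-Lipschitz functions of the noise, at every scale.
\item It follows that the weight $\psi^2$ homogenizes at every scale. We derive and solve a closed equation for its effective parameters.
\item On the ball where the Muckenhoupt bound is worst, we split the noise into a typical part and an $L^2$ shift. A blow-up limit and the sharp Sobolev inequality give a bound independent of $M$. Continuity in $\lambda$ then removes the assumption.
\end{enumerate}

\subsection{Localization at the optimal coupling threshold}

Our second result shows that the range in Theorem \ref{THM1} is optimal. It includes the endpoint.

\begin{theorem}\label{THM2}
Let $\lambda\ge\lambda_c$. With probability tending to one, there is $x_\eps\in\T^4$ such that
\[
\int_{\operatorname{dist}(x,x_\eps)>\eps\ell^5}\psi(x)^2\,dx\le e^{-\ell^2}.
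\]
Moreover, $\|(H-E_0+1)^{-1}f\|_{L^2}\to0$ in probability for every $f\in L^2(\T^4)$.
\end{theorem}

Any shift $c$ with $H+c\ge0$ satisfies $0\le(H+c+1)^{-1}\le(H-E_0+1)^{-1}$. Hence no semibounded renormalization has a non-zero limiting resolvent when $\lambda\ge\lambda_c$.

At $\lambda=\lambda_c$, the cost of a well and the number of its positions cancel to leading order. Following the treatment of the critical mass in \cite{OST}, we decompose the Gaussian field near the manifold of optimizers and compute the second order contribution of the orthogonal component. Translations alone give a count of order $\gamma$ in our argument, which is too small. The orthogonal component multiplies it by at least $\gamma^{-10/9}$. In \cite{OST}, the corresponding term suppresses concentration and the threshold belongs to the good phase. Here it has the opposite effect.

\begin{remark}
Our counterterm $\bar E_\eps$ is implicit, and we do not compare it with the diagrammatic counterterms of \cite{GR,DS}. For $\lambda_c\le\lambda<\sqrt2\,\pi$, the Green function at an energy far above $E_0$ may still have the Gaussian limit suggested by \cite{GR}. We do not address that question.
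\end{remark}

\begin{remark}
Several tools below are borrowed. Removing the potential by an exponential transformation is familiar from \cite{HL,MZ}. Sensitivity estimates in homogenization are developed in \cite{GO}. Homogenization one scale at a time appears in \cite{ABK,CMOW}, and an evolution in the logarithmic scale appears in \cite{DG}. Lemmas \ref{hom} and \ref{cond} adapt Tartar's oscillating test functions and his small amplitude expansion \cite{Ta}. Lemma \ref{clt} is a form of the Malliavin--Stein method \cite{NP}.
\end{remark}

\subsection{Notations}

Functions on $\T^4$ are identified with periodic functions on $\R^4$. We write $B_r(x)$ for a ball in $\R^4$, $B_r=B_r(0)$, $\fint$ for an average, and $\wk$ for weak convergence. The standard Gaussian tail is $\Psi(t)=\PP(N(0,1)\ge t)$.

Fix a smooth radial probability density $\eta$, compactly supported in $B_1$, with $\hat\eta\ge0$, and put $\chi=\dv(x\eta)$. We define $\eta_r,\chi_r$ in the same way as $\rho_\eps$. For any other function $f$, we write $f_r=\eta_r*f$ and $f_0=f$. We also set $d(r,r')=\min(r/r',r'/r)$. Sums over scales run over dyadic numbers in $(0,1]$.

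Section \ref{S2} collects Gaussian and weighted elliptic estimates. Section \ref{S3} derives a Harnack-type bound from the sharp Sobolev inequality. Theorems \ref{THM1} and \ref{THM2} are proved in Sections \ref{S4} and \ref{S5}.

\section{Review of Gaussian and weighted estimates}\label{S2}

\subsection{Gaussian estimates}

The functionals that we differentiate are locally Lipschitz functions of $\rho_\eps*\xi\in C(\T^4)$. Let $\D F\in L^2(\T^4)$ be the gradient of $F$ with respect to the shifts $\xi\mapsto\xi+k$, $k\in L^2$. Lipschitz constants refer to these shifts. Let $\xi'$ be an independent copy of $\xi$. For $0\le t\le1$, a superscript $(t)$ means evaluation at $t\xi+\sqrt{1-t^2}\,\xi'$. We use four classical facts; see \cite{Bog,NP}.
\begin{itemize}
\item[(G1)] (Poincar\'e) $\E|F-\E F|^q\lesssim_q\E\|\D F\|_{L^2}^q$ for $2\le q<\infty$.
\item[(G2)] (Borell, Sudakov--Tsirelson) Let $\PP(A)\ge\frac12$. Outside an event of probability $e^{-u^2/2}$, we can write $\xi=\zeta+k$ with $\zeta\in A$ and $\|k\|_{L^2}\le u$.
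\item[(G3)] (Ehrhard) If $F$ is concave, then so is $t\mapsto\Psi^{-1}(\PP(F<-t))$.
\item[(G4)] $\operatorname{Cov}(F,F')=\int_0^1\E\langle\D F,(\D F')^{(t)}\rangle\,dt$.
\end{itemize}

\begin{lemma}\label{clt}
Let $F_n$ be centered, with $\E\|\D F_n\|^2$ bounded. Suppose that
\[
\E\big|\langle\D F_n,(\D F_n)^{(t)}\rangle-\Gamma_n(t)\big|\to0,\qquad \int_0^t\Gamma_n\to c(t)
\]
for each $t$, where the $\Gamma_n$ are deterministic and uniformly bounded. Then $(F_n,F_n^{(t)})$ converges in law to a centered Gaussian pair with variances $c(1)$ and covariance $c(t)$.
\end{lemma}

\begin{proof}
View $Y=aF_n+bF_n^{(t)}$ as a functional of $(\xi,\xi')$. The inner product of its gradients at two $s$-correlated copies of $(\xi,\xi')$ equals $(a^2+b^2)\Gamma_n(s)+2abt\,\Gamma_n(st)+o_{L^1}(1)$. By (G4),
\[
\E[Ye^{i\tau Y}]=i\tau\big((a^2+b^2)c(1)+2ab\,c(t)\big)\E e^{i\tau Y}+o(1),
\]
locally uniformly in $\tau$. Solving this differential equation for $\E e^{i\tau Y}$ gives the claim.
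\end{proof}

\subsection{Response of the ground state}

Fix $p=100$. For a positive function $f$ and a ball $B$, set
\[
[f]_B=\Big(\fint_Bf^p\Big)^{1/p}\Big(\fint_Bf^{-p}\Big)^{1/p},\qquad
[f]=\sup_{x,\ r\le1}[f]_{B_r(x)}.
\]
Write $h=\log\psi$ and $w=\psi^2$, so that
\begin{equation}\label{gs}
(H-E_0)(\psi u)=-\psi^{-1}\dv(w\nabla u).
\end{equation}
The \emph{rescaled fields at scale $r$} are
\[
g(x)=h(rx)-h_r(0),\qquad W=e^{2g}.
\]

In this subsection we assume $[\psi]\le M$, and constants may depend on $M$. By periodicity, $\psi^p$ and $w$ are Muckenhoupt $A_2$ weights on $\R^4$. The reverse H\"older inequality for $\psi^{\pm p}$ \cite[Chapter V]{St} and Jensen's inequality give $p'>p$ such that
\begin{equation}\label{RH}
\int_Be^{p'|g|}\lesssim_B1
\end{equation}
for every ball $B$, uniformly in $r$. In particular, $W^{\pm1}$ are bounded in $L^{50}(B)$. By the H\"older and Sobolev inequalities,
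\begin{equation}\label{Sob}
\|\nabla u\|_{L^{19/10}(B)}+\|W\nabla u\|_{L^{19/10}(B)}+\Big\|u-\fint_Bu\Big\|_{L^{7/2}(B)}
\lesssim_B\Big(\int_BW|\nabla u|^2\Big)^{1/2}.
\end{equation}
The mean can be dropped if $u$ vanishes on $\partial B$. The embedding $W^{1,19/10}(B)\subset L^{7/2}(B)$ is compact.

Define
\[
\En_r(u;x)=r\bigg(\frac{\int_{B_r(x)}w|\nabla u|^2}{\int_{B_r(x)}w}\bigg)^{1/2},\qquad
m_r(k;x)=r^2\Big(\fint_{B_r(x)}|k|^{3/2}\Big)^{2/3}.
\]
Let $\mathcal A_r(x)$ be the set of points of $\T^4$ whose distance from $x$ lies in $(r/2,r]$. For dyadic $r$, H\"older's inequality gives
\begin{equation}\label{mr}
m_r(k;x)\lesssim\sum_{r'\le r}(r'/r)^{2/3}\|k\|_{L^2(\mathcal A_{r'}(x))},
\qquad\text{hence}\qquad \sum_rm_r(k;x)^2\lesssim\|k\|_{L^2}^2.
\end{equation}
The same holds on $\R^4$, and these constants are absolute.

\begin{lemma}\label{resp}
There is $\alpha=\alpha(M)>0$ with the following property. If $k\in L^2(\T^4)$ and $u$ is a periodic solution of
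\begin{equation}\label{lin}
-\dv(w\nabla u)=w\Big(k-\int_{\T^4}wk\Big),
\end{equation}
then $\En_r(u;x)\lesssim\sum_{r'}d(r,r')^\alpha\|k\|_{L^2(\mathcal A_{r'}(x))}$ for $r\le1$. In particular,
\[
\|u\|_{\rm BMO}^2+\sum_r\En_r(u;x)^2\lesssim\|k\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}
Put $k'=k-\int wk$. Let $\tilde u$ solve $\dv(w\nabla\tilde u)=0$ in $B_r(x)$ with $\tilde u=u$ on the boundary. Then $\En_r(\tilde u)\le\En_r(u)$. Testing the equation for $u-\tilde u$ with $u-\tilde u$ and using \eqref{Sob}, we get $\En_r(u-\tilde u)\lesssim m_r(k')$.

Fabes, Kenig, and Serapioni \cite{FKS} proved the scale-invariant interior H\"older estimate for solutions of $\dv(w\nabla\tilde u)=0$, with exponent $\alpha_0\in(0,1)$ and constant depending only on the $A_2$ constant of $w$. Together with Caccioppoli's inequality and \eqref{Sob}, it gives $\En_{\vartheta r}(\tilde u)\lesssim\vartheta^{\alpha_0}\En_r(\tilde u)$ for $\vartheta\le\frac14$. Therefore
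\[
\En_{\vartheta r}(u)\le C\vartheta^{\alpha_0}\En_r(u)+C_\vartheta m_r(k').
\]
Testing \eqref{lin} with $u$ gives $\En_1(u)\lesssim m_1(k)$. Also, $m_r(k')\lesssim m_r(k)+r^2m_1(k)$. Fixing a small $\vartheta$ and iterating, we obtain $\En_r(u)\lesssim\sum_{r'\ge r}(r/r')^{\alpha_0/2}m_{r'}(k)$. Now insert \eqref{mr}. The BMO bound follows from \eqref{Sob}.
\end{proof}

\begin{corollary}\label{lip}
Let a dot denote the derivative in a direction $k$ with $\|k\|_{L^2}=1$. If $[\psi]\le M$, then for every ball $B$, every $q<\infty$ and every scale $r\le1$,
\begin{equation}\label{lip1}
\|\dot h\|_{\rm BMO}+\|\dot g\|_{L^q(B)}+\Big(\int_BW|\nabla\dot g|^2\Big)^{1/2}\lesssim_{B,q}\gamma.
\end{equation}
For $0\le r\le r'$ and $\eps\le r'\le1$,
\begin{equation}\label{lip2}
|\dot h_r-\dot h_{r'}|\lesssim\gamma\Big(1+\log\frac{r'}{r\vee\eps}\Big)^{1/2}.
\end{equation}
Finally, $\min([\psi],M)$ is globally $C(M)\gamma$-Lipschitz.
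\end{corollary}

\begin{proof}
The ground state is simple, so it depends smoothly on the potential. By \eqref{gs}, $\dot h$ solves \eqref{lin} with $k$ replaced by $\gamma\rho_\eps*k$. Lemma \ref{resp} and the John--Nirenberg inequality give \eqref{lip1}.

For \eqref{lip2}, telescope over scales and use the square sum in Lemma \ref{resp}. The scales $r<\eps$ contribute $O(\gamma)$ in total, since $\|\rho_\eps*k\|_\infty\lesssim\eps^{-2}$ gives $\En_r(\dot h)\lesssim\gamma(r/\eps)^\alpha$.

The derivative of $\log[\psi]_B$ is the difference of the averages of $\dot h$ over $B$ with the weights $\psi^p$ and $\psi^{-p}$. By \eqref{RH} and \eqref{lip1}, it is $O(\gamma)$, uniformly in $B$, on the open set $\{[\psi]<M+1\}$. This proves the last claim.
\end{proof}

\section{Sharp Sobolev inequality}\label{S3}

By Aubin \cite{Au} and Talenti \cite{Tal}, $S\|u\|_{L^4}^2\le\|\nabla u\|_{L^2}^2$ on $\R^4$, with equality for
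\[
U_*(x)=\frac{\sqrt8}{1+|x|^2},\qquad \int|\nabla U_*|^2=\int U_*^4=S^2=\frac{32\pi^2}3.
\]
The sharp constant enters the proof of Theorem \ref{THM1} through the next lemma.

\begin{lemma}\label{harn}
Let $\|V\|_{L^2(\R^4)}\le S'<S$. Let $f\in H^1_{\rm loc}(\R^4)$ be positive almost everywhere and solve $-\Delta f=Vf$. Then $[f]_B\le C(S')$ for every ball $B$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a cutoff function. Testing with $\varphi^2f$ gives
\[
(S-S')\|\varphi f\|_{L^4}^2\le\int|\nabla\varphi|^2f^2.
\]
Thus $(\fint_Bf^4)^{1/4}\lesssim(\fint_{2B}f^2)^{1/2}$ for all balls. By the usual interpolation argument \cite[Lemma 3.38]{HKM}, the exponent $2$ can be replaced by any $\delta>0$. Testing with $\varphi^2/(f+\tau)$ and letting $\tau\downarrow0$ gives $\int_{B_r(x)}|\nabla\log f|^2\lesssim r^2$, so $\|\log f\|_{\rm BMO}\lesssim1$. The John--Nirenberg and Jensen inequalities now yield
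\[
\Big(\fint_{B_{2r}(x)}f^4\Big)^{1/4}\lesssim f_r(x)\sim f_{2r}(x).
\]

The function $\eta-\eta_2$ is radial with mean zero. By Newton's theorem, it is the Laplacian of a smooth function supported in $B_2$. Hence
\[
|f_r(x)-f_{2r}(x)|\lesssim r^2\fint_{B_{2r}(x)}|V|f\lesssim m_{2r}(V;x)f_r(x).
\]
By scaling, we may take $B=B_1$ and $f_1(0)=1$. Then \eqref{mr} and the Cauchy--Schwarz inequality give $|\log f_r|\lesssim1+|\log r|^{1/2}$ on $B_1$. Moreover, $\int m_r(V;x)^pdx\lesssim\int m_r(V;x)^2dx\lesssim r^4$. Consequently,
\[
\|f_r^{\pm1}-f_{2r}^{\pm1}\|_{L^p(B_1)}\lesssim r^{4/p}e^{C|\log r|^{1/2}}.
\]
This is summable over dyadic $r$, which bounds $\|f^{\pm1}\|_{L^p(B_1)}$.
\end{proof}

\section{Delocalization below the threshold}\label{S4}

Fix $\lambda_0<\lambda_c$. The main estimate of this section is the following.

\begin{proposition}\label{apriori}
There is $M=M(\lambda_0,\rho)$ such that $\inf_{0<\lambda\le\lambda_0}\PP([\psi]\le M)\to1$ as $\eps\to0$.
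\end{proposition}

We consider a sequence $\eps\to0$ and couplings $\gamma=\lambda_\eps\ell^{-1/2}$, where $0<\lambda_\eps\le\lambda_0$ and $\lambda_\eps\to\lambda$. The value $\lambda=0$ is allowed. Until the proof of Proposition \ref{apriori}, we assume that
\begin{equation}\label{hyp}
\PP([\psi]\le M)\to1\quad\text{for some }M,
\end{equation}
and constants may depend on this $M$. We say that a sequence of scales $r=\eps^{1-s_\eps}\in[\eps,1]$ has \emph{exponent} $s$ if $s_\eps\to s$.

\subsection{Self-averaging and homogenization}

Let $\Omega=\{[\psi]\le M+1\}$ and $\theta=\min(1,(M+1-[\psi])_+)$. Then $\theta$ is invariant under the symmetries of the torus, $\PP(\theta=1)\to1$, and $\|\D\theta\|\lesssim\gamma$. By (G1),
\begin{equation}\label{poi}
\E|\theta F-\E\theta F|^q\lesssim_q\E\big[\ind_\Omega(\|\D F\|+\gamma|F|)^q\big].
\end{equation}
For $0\le r\le r'$, put $X_{r,r'}=h_r(0)-h_{r'}(0)$, and let $X_r=X_{0,r}$. Stationarity, \eqref{RH}, and Jensen's inequality give
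\begin{equation}\label{ui}
\E\theta X_{r,r'}=0,\qquad \E\big[\ind_\Omega e^{p'|X_{r,r'}|}\big]\lesssim1.
\end{equation}
From \eqref{poi} and Corollary \ref{lip}, we obtain for $\eps\le r'\le1$ and bounded $x$
\begin{equation}\label{mom}
\|\theta X_{r,r'}\|_{L^q(\PP)}\lesssim\gamma\Big(1+\log\frac{r'}{r\vee\eps}\Big)^{1/2},\qquad
\|\theta(h_{r'}(r'x)-h_{r'}(0))\|_{L^q(\PP)}\lesssim\gamma.
\end{equation}

\begin{lemma}\label{lln}
Fix $\varphi\in C_c(\R^4)$, $|z|\le p$ and $t\in[0,1]$. Let $g,W$ be the fields at scale $r$. Uniformly in $r\in[\eps,1]$ and $\tau\in[0,1]$, the quantities
\[
\int\varphi\big(e^{zg_\tau}-\E[\theta e^{zX_{\tau r,r}}]\big),\qquad
\int\varphi\big(WW^{(t)}-\E[\theta\theta^{(t)}e^{2X_r+2X_r^{(t)}}]\big)
\]
tend to zero in probability. If $\eps/r\to0$, so does $\|\rho_{\eps/r}*(\varphi W)-\varphi W\|_{L^2}$.
\end{lemma}

\begin{proof}
By \eqref{RH} and \eqref{lip1}, $F=\int\varphi e^{zg_\tau}$ is bounded on $\Omega$ and has gradient $O(\gamma)$ there. Thus $\theta F-\E\theta F\to0$ by \eqref{poi}. In the expectation, we may replace the normalization $h_r(0)$ by $h_r(rx)$, by \eqref{mom} and uniform integrability. The integrand is then $\varphi$ times a stationary field, which proves the first claim. The second is proved in the same way in the variables $(\xi,\xi')$.

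By \eqref{mom}, $h(x)-h(y)\to0$ in probability, uniformly in $|x-y|\le\eps$. Together with \eqref{RH}, this gives the last claim.
\end{proof}

Let $\Phi^i$ solve $\dv(W\nabla\Phi^i)=0$ in $B_1$ with $\Phi^i=x_i$ on $\partial B_1$. By the symmetries of the cube, there is a number $a_\eps(r)$ such that
\[
\E\Big[\theta\fint_{B_1}W\nabla\Phi^i\Big]=a_\eps(r)e_i,\qquad i=1,\dots,4.
\]
We have $a_\eps(r)\sim1$, because
\begin{equation}\label{VR}
\Big(\fint_{B_1}W^{-1}\Big)^{-1}\le\fint_{B_1}W|\nabla\Phi^i|^2=\fint_{B_1}W\partial_i\Phi^i\le\fint_{B_1}W.
\end{equation}

We say that a deterministic sequence of weights $W_n$ \emph{has conductivity $a$} if the following holds for every ball $B$ and along every subsequence. If $u_n\to u$ in $L^1(B)$, the energies $\int_BW_n|\nabla u_n|^2$ are bounded, and $\dv(W_n\nabla u_n)$ is bounded in $L^{3/2}(B)$, then $W_n\nabla u_n\wk a\nabla u$.

\begin{lemma}\label{hom}
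There are events $A_\eps(r)\subset\{[\psi]\le M\}$, with $\inf_{\eps\le r\le1}\PP(A_\eps(r))\to1$, that have the following property. Take any sequence of scales $r$ with $a_\eps(r)\to a$, and any sequence of realizations in $A_\eps(r)$. Then the weights $W$ have conductivity $a$, and $e^{zg}-\E[\theta e^{zX_r}]\wk0$ in $L^1_{\rm loc}$ for all integers $|z|\le p$. The same is true along subsequences.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi^i$. The maximum principle gives $|\Phi|\le1$. We differentiate the equation for $\Phi$ and test with $\dot\Phi$. We also test the original equation with $\dot g^2(\Phi-x_i)$. These give, in turn,
\[
\int_{B_1}W|\nabla\dot\Phi|^2\le4\int_{B_1}\dot g^2W|\nabla\Phi|^2\lesssim\int_{B_1}W(\dot g^2+|\nabla\dot g|^2)\lesssim\gamma^2.
\]
By \eqref{poi}, $\int\varphi\nabla\Phi$ and $\int\varphi W\nabla\Phi$ therefore concentrate around their $\theta$-weighted expectations, uniformly in $r$. By stationarity and \eqref{mom}, the corresponding quantities for $W(y+\cdot)$ concentrate around the same values.

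Let $\varphi$ range over a countable dense family and $y$ over $\mathbb Q^4$, and include the first quantity of Lemma \ref{lln} with $\tau=0$ and integer $z$. We obtain countably many differences $F_j$, each tending to zero in probability uniformly in $r$. Set
\[
A_\eps(r)=\Big\{[\psi]\le M,\ \sum_j2^{-j}\min(1,|F_j|)\le\delta_\eps\Big\},
\]
where $\delta_\eps\to0$ sufficiently slowly.

It remains to identify the conductivity. Along a subsequence, there are $X$ and $Y$ on $B_1$ such that, for every rational $y$, the solutions $\Phi$ for $W(y+\cdot)$ converge to $X$ in $L^{7/2}$ and their fluxes converge weakly to $Y$ in $L^{19/10}$. We have $\dv Y=0$, $\fint\nabla X=e_i$, and $\fint Y=ae_i$.

Let $u_n$ be as in the definition of conductivity. We may assume that $W_n\nabla u_n\wk J$, and we set $f=-\dv J$. Let $\tilde\varphi\in C_c^\infty(B\cap B_1(y))$. Test the equation for $u_n$ with $\tilde\varphi\,\Phi(\cdot-y)$ and the equation for $\Phi(\cdot-y)$ with $\tilde\varphi u_n$, and subtract. The limit is
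\[
\int X(x-y)J\cdot\nabla\tilde\varphi-\int u\,Y(x-y)\cdot\nabla\tilde\varphi=\int f\tilde\varphi X(x-y).
\]
Choose $\tilde\varphi(x)=\varphi(x)\beta(x-y)$ with $\varphi\in C_c^\infty(B)$ and $\beta\in C_c^\infty(B_1)$. The identity extends to all $y$ by continuity. Integrating it in $y$ gives
\[
\int\varphi J\cdot\int\beta\nabla X=\int\varphi\nabla u\cdot\int\beta Y.
\]
Letting $\beta\uparrow\ind_{B_1}$, we conclude that $J_i=a\,\partial_iu$.
\end{proof}

\subsection{Gaussian increments}

Define the uniformly bounded numbers
\[
q_\eps(t,r)=a_\eps(r)^{-2}\,\E\big[\theta\theta^{(t)}e^{2X_r+2X_r^{(t)}}\big].
\]

\begin{lemma}\label{cov}
Fix $t\in[0,1]$ and let $F=\theta X_{r,r'}$. Uniformly in $0\le r\le r'$ with $\eps\le r'\le1$,
\[
\E\bigg|\langle\D F,(\D F)^{(t)}\rangle-\frac{\gamma^2}{8\pi^2}\int_{r\vee\eps}^{r'}q_\eps(t,\sigma)\frac{d\sigma}\sigma\bigg|=o(\gamma^2\ell).
\]
\end{lemma}

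\begin{proof}
By \eqref{lip2} and \eqref{ui}, the scales below $\eps$ and the term containing $\D\theta$ contribute $O(\gamma^2\ell^{1/2})$. We may thus take $r\ge\eps$ and differentiate only
\[
X_{r,r'}=\int_r^{r'}\langle h,\chi_\sigma\rangle\frac{d\sigma}\sigma.
\]
Let $U^\sigma$ solve $-\dv(w\nabla U^\sigma)=\chi_\sigma$ on $\T^4$ with $\int wU^\sigma=0$, and put $K^\sigma=wU^\sigma$. Solutions of \eqref{lin} satisfy $\langle u,\chi_\sigma\rangle=\langle k,K^\sigma\rangle$. Hence $\D\langle h,\chi_\sigma\rangle=\gamma\rho_\eps*K^\sigma$. Lemma \ref{resp} and duality give
\begin{equation}\label{tail}
\|K^\sigma\|_{L^2(\mathcal A_{\sigma'}(0))}\lesssim d(\sigma,\sigma')^\alpha\quad\text{on }\Omega.
\end{equation}
It follows that, on $\Omega\cap\Omega^{(t)}$ and for $\sigma,\sigma'\ge\eps$,
\begin{equation}\label{orth}
|O(\sigma,\sigma')|\lesssim d(\sigma,\sigma')^{\alpha/2},\qquad
O(\sigma,\sigma'):=\langle\rho_\eps*K^\sigma,\rho_\eps*(K^{\sigma'})^{(t)}\rangle.
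\end{equation}

Fix $b>0$ and take any sequence $\sigma\in[\eps\ell,\ell^{-1}]$. Pass to a subsequence with $a_\eps(\sigma)\to a$, and take realizations in $A_\eps(\sigma)$. At scale $\sigma$, we have
\[
\sigma^2K^{b\sigma}(\sigma\,\cdot)=W\tilde U,\qquad -\dv(W\nabla\tilde U)=\chi_b.
\]
Lemma \ref{resp} with $k=\chi_{b\sigma}/w$ bounds the energy of $\tilde U$ on each ball, and \eqref{tail} bounds $W\tilde U$ in $L^2$. So $\tilde U$ is precompact in $L^{7/2}_{\rm loc}$. Any limit $U$ solves $-a\Delta U=\chi_b$. It belongs to $L^2(\R^4)$, since the weak limits of $W$ are positive constants. Thus $U=a^{-1}(-\Delta)^{-1}\chi_b$, which has compact support by Newton's theorem. The tails of $W\tilde U$ are uniformly small by \eqref{tail}, so $W\tilde U-WU\to0$ in $L^2$ of the rescaled torus.

The same argument applies to the second copy of the noise. By Lemma \ref{lln},
\[
O(\sigma,b\sigma)-q_\eps(t,\sigma)\langle\Delta^{-1}\chi,\Delta^{-1}\chi_b\rangle\to0
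\]
in probability, uniformly in $\sigma\in[\eps\ell,\ell^{-1}]$. The other scales have logarithmic measure $O(\log\ell)$. Since $\int_0^\infty\hat\chi(bk)\frac{db}b=1$ for $k\neq0$, we have
\[
\int_0^\infty\langle\Delta^{-1}\chi,\Delta^{-1}\chi_b\rangle\frac{db}b
=\frac1{(2\pi)^4}\int_{\R^4}\frac{\hat\chi(k)}{|k|^4}dk=\frac1{8\pi^2}.
\]
Integrate in $\sigma$ and $b$, using \eqref{orth} for dominated convergence.
\end{proof}

The functions
\begin{equation}\label{ceps}
c_\eps(t,s)=\frac{\lambda_\eps^2}{8\pi^2}\int_0^s\!\!\int_0^tq_\eps(t',\eps^{1-s'})\,dt'ds'
\end{equation}
are uniformly Lipschitz on $[0,1]^2$. We pass to a subsequence along which they converge to a function $c$, and we set $v(s)=c(1,s)$.

Let $r\le r'$ have exponents $s\le s'$. By Lemmas \ref{clt} and \ref{cov}, $X_{r,r'}$ converges in law to $N(0,v(s')-v(s))$. Likewise, $(X_r,X_r^{(t)})$ converges to a centered Gaussian pair with variances $v(s)$ and covariance $c(t,s)$. By \eqref{ui}, for $|z|\le p$,
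\begin{equation}\label{expm}
\begin{gathered}
\E\theta e^{zX_r}\to e^{z^2v(s)/2},\qquad
\E\theta e^{zX_{r,r'}}\to e^{z^2(v(s')-v(s))/2},\\
\E\theta\theta^{(t)}e^{2X_r+2X_r^{(t)}}\to e^{4v(s)+4c(t,s)}.
\end{gathered}
\end{equation}

\subsection{The effective conductivity and the flow of the coupling}

\begin{lemma}\label{cond}
If $r$ has exponent $s$, then $a_\eps(r)\to e^{v(s)}$.
\end{lemma}

\begin{proof}
For $s=0$, this follows from \eqref{VR}, Lemma \ref{lln} and \eqref{expm}. Let $r,r'$ have exponents $s$ and $s+\delta$ with $\delta>0$, and suppose that $a_\eps(r)\to a$ and $a_\eps(r')\to a'$. Put $\nu=v(s+\delta)-v(s)=O(\delta)$. We will show that
\begin{equation}\label{step}
a'=ae^\nu\big(1+O(\delta^{3/2})\big).
\end{equation}
The lemma follows by dividing $[0,s]$ into $N$ equal steps and letting $N\to\infty$.

\smallskip
\noindent$\bullet$ \textbf{Step 1:} \emph{removing the scales below $r$.}
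Let $g,W,\Phi^i$ be taken at scale $r'$, and let $\tau=r/r'\to0$. On $B=B_{1/2}$, define
\[
P^i=\eta_\tau*\nabla\Phi^i,\qquad J^i=\eta_\tau*(W\nabla\Phi^i).
\]
We claim that
\begin{equation}\label{const}
J^i-ae^{2g_\tau}P^i\to0\quad\text{in }L^{3/2}(B),\text{ in probability}.
\end{equation}
Let $\tilde W$ be the weight at scale $r$. Let $\mathcal D$ be the supremum of $|\int\eta(\tilde W-a)\nabla u|$ over all solutions of $\dv(\tilde W\nabla u)=0$ in $B_1$ with $\int_{B_1}\tilde W|\nabla u|^2\le1$. By Lemma \ref{hom} and compactness, $\mathcal D\to0$ in probability. Writing $\mathcal D(y)$ for the same quantity centered at $y$, we have
\[
|J^i-ae^{2g_\tau}P^i|(x)\lesssim\mathcal D(r'x)\,e^{g_\tau(x)}\Big(\fint_{B_\tau(x)}W|\nabla\Phi^i|^2\Big)^{1/2}.
\]
By stationarity, the first factor tends to zero in measure. The other two are bounded in $L^2(B)$ on $\Omega$. The left side is bounded in $L^{7/4}(B)$ on $\Omega$, by \eqref{RH} and \eqref{Sob}. This proves \eqref{const}.

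\smallskip
\noindent$\bullet$ \textbf{Step 2:} \emph{expansion in the contrast.}
Set $b=(e^{2g_\tau-2\nu}-1)\ind_B$. By Lemma \ref{lln} and \eqref{expm}, we can choose a subsequence and realizations in $A_\eps(r')$ along which \eqref{const} holds and
\[
b\wk0,\qquad b^2\wk e^{4\nu}-1\ \text{ on }B,\qquad\limsup\|b\|_{L^{10}}\lesssim\delta^{1/2}.
\]
The limit of $\Phi^i$ is harmonic with boundary values $x_i$. Hence $P^i\wk e_i$ and $J^i\wk a'e_i$.

Let $\Pi=\nabla\Delta^{-1}\dv$ on $\R^4$. Suppose that vector fields $F$, supported in $B$, converge weakly in $L^5$ to $\bar F$. The field $P^i$ is a gradient and $J^i$ is divergence free. By the div--curl lemma, $(1-\Pi)(F-\bar F)\cdot P^i$ and $\Pi(F-\bar F)\cdot J^i$ tend to zero as distributions on $B$. With \eqref{const}, this gives
\begin{equation}\label{dc}
F\cdot P^i+b\,\Pi(F-\bar F)\cdot P^i\wk\bar F\cdot e_i.
\end{equation}
Apply \eqref{dc} first to $F=be_i$, and then, along a further subsequence, to $F^i=b\,\Pi(be_i)$. Since $\limsup\|b\,\Pi(F^i-\bar F^i)\|_{L^{10/3}}\lesssim\delta^{3/2}$, we obtain
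\[
\frac{a'}{ae^{2\nu}}=\text{w-}\lim\,(1+b)P^i\cdot e_i=1-\bar F^i\cdot e_i+O_{L^1(B)}(\delta^{3/2}).
\]
The symbol of $\Pi$ has trace one, so $\sum_iF^i\cdot e_i=b^2$. Averaging over $i$ yields
\[
\frac{a'}{ae^{2\nu}}=1-\tfrac14(e^{4\nu}-1)+O(\delta^{3/2}),
\]
which is \eqref{step}.
\end{proof}

We can now solve for $v$. By Lemma \ref{cond} and \eqref{expm},
\begin{equation}\label{q}
q_\eps(t,r)\to q(t,s):=e^{2v(s)+4c(t,s)}
\end{equation}
whenever $r$ has exponent $s$. Passing to the limit in \eqref{ceps}, we see that $C=\partial_sc$ satisfies $C(t,s)=\frac{\lambda^2}{8\pi^2}\int_0^tq(t',s)\,dt'$. In particular, $C$ is continuously differentiable and $v'=C(1,\cdot)$. Differentiating in $s$ gives
\[
v''=\int_0^1(2v'+4C)\,\partial_tC\,dt=4(v')^2,\qquad v(0)=0,\quad v'(0)=\frac{\lambda^2}{8\pi^2}.
\]
Therefore
\begin{equation}\label{flow}
v(s)=-\frac14\log\Big(1-\frac{\lambda^2s}{2\pi^2}\Big),\qquad
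\int_0^1q(t,s)\,dt=\Big(1-\frac{\lambda^2s}{2\pi^2}\Big)^{-1}.
\end{equation}
If $\lambda=0$, then $c=0$ and $q=1$, so \eqref{flow} holds in that case too. These expressions depend neither on the subsequence nor on $M$.

\subsection{Closing the a priori bound}

\begin{lemma}\label{improve}
There is $M_0=M_0(\lambda_0,\rho)\ge1$, independent of $M$, such that \eqref{hyp} implies $\PP([\psi]\le M_0)\to1$.
\end{lemma}

\begin{proof}
With probability tending to one, $|E_0|\le\|\gamma\rho_\eps*\xi\|_\infty\le C(\lambda_0,\rho)\eps^{-2}$. The classical Harnack inequality then bounds $[\psi]_B$, independently of $M$, for all balls of radius at most $2\eps$.

For the other balls, it suffices to bound $[\psi]_{B_{2r}(x)}$ for dyadic $r\in[\eps,1]$ and $x\in\frac r2\Z^4$. There are $O(\ell)$ such scales and $O(r^{-4})$ centers for each. Apply (G2) and a union bound. With probability tending to one, for all these $r$ and $x$,
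\begin{equation}\label{bor}
\xi(x+\cdot)=\zeta+k,\qquad\zeta\in A_\eps(r),\qquad\|k\|_{L^2}^2\le8\log(1/r)+4\log\ell.
\end{equation}
Take any deterministic sequence of such decompositions with $[\psi]\le M$. We may assume that $x=0$ and that $r$ has an exponent $s$. It is enough to bound $\limsup[\psi]_{B_{2r}}$ in terms of $\lambda_0$ alone.

Let $g,W$ be the fields of $\zeta$ at scale $r$, and let $\tilde g$ be the field of $\xi$. By \eqref{gs}, $\tilde f=e^{\tilde g-g}$ solves
\[
-\dv(W\nabla\tilde f)=\tilde VW\tilde f,\qquad
\tilde V(x)=r^2\big(\gamma\rho_\eps*k(rx)+E_0(\xi)-E_0(\zeta)\big).
\]
Both ground states are bounded in $L^4$, so the variational principle gives $|E_0(\xi)-E_0(\zeta)|\lesssim\gamma\|k\|_{L^2}$. If $r\to0$, the constant term in $\tilde V$ tends to zero. If $r\gtrsim1$, then $\gamma\|k\|_{L^2}\to0$. In either case, \eqref{bor} shows that, for every ball $B$,
\[
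\limsup\|\tilde V\|_{L^2(B)}^2\le8\lambda^2(1-s).
\]

The functions $\tilde f^{\pm1}$ are bounded in $L^{50}_{\rm loc}$, and Caccioppoli's inequality bounds $\int_BW|\nabla\tilde f|^2$. These bounds depend on $M$, but we use them only for compactness. Along a subsequence, $\tilde f\to f$ almost everywhere and in $L^{10}_{\rm loc}$, with $f^{\pm1}\in L^{50}_{\rm loc}$. Also, $\tilde VW\wk e^{v(s)}V$ in $L^{19/10}_{\rm loc}$ for some $V$. Lemmas \ref{hom} and \ref{cond} give
\[
-\Delta f=Vf\quad\text{on }\R^4,
\]
and $f\in H^1_{\rm loc}$ by elliptic regularity. Since $W^2\wk e^{8v(s)}$, the Cauchy--Schwarz inequality and \eqref{flow} yield
\begin{equation}\label{key}
\|V\|_{L^2(\R^4)}^2\le8\lambda^2(1-s)e^{6v(s)}
\le8\lambda_0^2\,\frac{1-s}{(1-\frac23s)^{3/2}}\le8\lambda_0^2<S^2.
\end{equation}
Here we used $\lambda^2/2\pi^2\le\frac23$ and Bernoulli's inequality. Lemma \ref{harn} now gives $[f]_{B_2}\le C(\lambda_0)$.

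Finally, $e^{\pm p\tilde g}=\tilde f^{\pm p}e^{\pm pg}$ is uniformly integrable by \eqref{RH}, and $e^{\pm pg}\wk e^{p^2v(s)/2}$. By Egorov's theorem,
\[
\limsup\,[\psi]_{B_{2r}}\le e^{pv(s)}[f]_{B_2}\le3^{p/4}C(\lambda_0).\qedhere
\]
\end{proof}

\begin{remark}
The functions $1-s$ and $(1-\frac23s)^{3/2}$ in \eqref{key} are tangent at $s=0$. This is why the argument needs the exact constants in Lemmas \ref{cov} and \ref{cond} to reach $\lambda_c$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $F=\min([\psi],M_0+2)$. By Corollary \ref{lip} and (G1), $\operatorname{Var}F\lesssim\ell^{-1}$ uniformly in $\lambda\le\lambda_0$. For fixed $\eps$, $\E F$ is continuous in $\lambda$ and equals $1$ at $\lambda=0$.

Suppose that $\sup_{\lambda\le\lambda_0}\E F\ge M_0+1$ along a sequence $\eps\to0$. Choose $\lambda_\eps$ with $\E F=M_0+1$, and pass to a convergent subsequence. Then $[\psi]\to M_0+1$ in probability. So \eqref{hyp} holds with $M=M_0+2$, and Lemma \ref{improve} gives a contradiction. Hence $\E F<M_0+1$ for all small $\eps$ and all $\lambda\le\lambda_0$. The proposition follows from Chebyshev's inequality.
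\end{proof}

\subsection{Proof of Theorem \ref{THM1}}\label{SS45}

By Proposition \ref{apriori}, assumption \eqref{hyp} holds. We use the preceding results at scale $r=1$, where $w=W/\int_{\T^4}W$ and $e^{-v(1)}=\kappa$. Along realizations in $A_\eps(1)$, the weights $w$ have conductivity $\kappa$, and
\[
w\wk1,\qquad\psi\wk\sqrt\kappa,\qquad w^2\wk\kappa^{-4}.
\]
Moreover, $\log\psi(0)=X_1-v(1)+o(1)$. This proves (ii). By Lemma \ref{lln} and \eqref{q}, we also have
\begin{equation}\label{ww}
ww^{(t)}\wk\kappa^2q(t,1)\quad\text{in probability},\qquad\int_0^1q(t,1)\,dt=\kappa^{-4}.
\end{equation}

Fix $\nu>0$ and let $R_\nu=(\nu-\kappa\Delta)^{-1}$. For a bounded sequence $F$ in $L^2$, write $(H-E_0+\nu)^{-1}F=\psi u$. Then
\begin{equation}\label{res}
-\dv(w\nabla u)+\nu wu=\psi F,
\end{equation}
and $\int w(|\nabla u|^2+u^2)$ is bounded. By compactness and Lemma \ref{hom}, $u-R_\nu(\psi F)\to0$ in $L^{7/2}$. Hence
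\[
\|(H-E_0+\nu)^{-1}-\psi R_\nu\psi\|_{L^2\to L^2}\to0.
\]
The operator $\psi R_\nu\psi$ has the same non-zero eigenvalues as $R_\nu^{1/2}wR_\nu^{1/2}$. The latter converges in norm to $R_\nu$, because $w\wk1$ in $L^3$ and $H^1\subset L^3$ is compact. Thus $E_j-E_0\to\kappa\mu_j$.

For the fluctuations of $E_0$, define
\[
E^\flat=\inf\{\langle u,Hu\rangle:\|u\|_{L^2}=1,\ \|u\|_{L^4}\le K\}.
\]
This is globally $K^2\gamma$-Lipschitz, and it equals $E_0$ on $\Omega$ if $K$ is large. By (G1),
\begin{equation}\label{tight}
\gamma^{-1}(E_0-\bar E_\eps)\ \text{ is bounded in probability}.
\end{equation}
This bound uses only \eqref{hyp}, so it also holds when $\lambda_\eps\to0$. We have $\D E_0=-\gamma\rho_\eps*w$. Lemmas \ref{clt} and \ref{lln} and \eqref{ww} show that $\gamma^{-1}(E^\flat-\E E^\flat)$ converges to $N(0,\kappa^{-2})$. It follows that $\bar E_\eps-\E E^\flat=o(\gamma)$, which completes the proof of (i).

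For (iii), note that $G_\eps=(H-E_0+\nu)^{-1}$ with $\nu=E_0-\bar E_\eps+\kappa\to\kappa$. Let $\tilde\theta$ be the product of $\theta$ and a Lipschitz cutoff that equals $1$ for $|\nu-\kappa|\le\kappa/4$ and $0$ for $|\nu-\kappa|\ge\kappa/2$. Then $\E\|\D\tilde\theta\|^2=o(\gamma^2)$. Set $\bar G_\eps=\E[\tilde\theta G_\eps]$.

For smooth $f,f'$, write $G_\eps f=\psi u$ and $G_\eps f'=\psi u'$. Equation \eqref{res} has the form \eqref{lin} with $k=f/\psi-\nu u$. By Lemma \ref{resp}, $u$ is bounded in every $L^q$ on the support of $\tilde\theta$. Therefore $u\to R_\kappa(\sqrt\kappa f)=\kappa^{-1/2}Gf$ in every $L^q$, in probability. In particular, $G_\eps f\wk Gf$. Furthermore,
\[
\gamma^{-1}\D\langle f,G_\eps f'\rangle=\rho_\eps*(wuu')=\kappa^{-1}w\,Gf\cdot Gf'+o_{L^2}(1).
\]
By \eqref{ww} and Lemma \ref{clt}, $\gamma^{-1}\langle f,(\tilde\theta G_\eps-\bar G_\eps)f'\rangle$ converges to a centered Gaussian with variance $\kappa^{-4}\|Gf\cdot Gf'\|_{L^2}^2$. The same argument applies to linear combinations. Since $\PP(\tilde\theta=1)\to1$, this proves (iii). \qed

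\section{Localization at and above the threshold}\label{S5}

Fix $\lambda\ge\lambda_c$. We dilate space by $\eps^{-1}$ and multiply energies by $\eps^2$. In these units, $H=-\Delta-\gamma\rho*\xi$ on a torus of side $\eps^{-1}$. Let $E(Q)$ be its lowest Dirichlet eigenvalue in a cube $Q$. It is a concave function of $\xi$ and depends only on the noise within distance $1$ of $Q$.

Set $R=\ell^2$, and fix a cube $Q$ of side $R$. The law of $E(Q)$ does not change if we place $Q$ in an auxiliary torus $\T'$ of side $2R$. Let $E'$ be the ground state energy on $\T'$, and let $\bar E$ be its median. Since $E(Q)\ge E'$, we have $\PP(E(Q)<\bar E)\le\frac12$. The main estimate is a lower bound on the probability of a well.

\begin{proposition}\label{well}
For small $\eps$, we have $\PP\big(E(Q)<\bar E-\ell^{-3}\big)\ge\ell^{1/20}(\eps R)^4$.
\end{proposition}

We prove it in the next three subsections, where we work on $\T'$ and $\fint$ denotes the average over $\T'$.

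\subsection{Coordinates along the manifold of optimizers}

Let $\beta$ be a smooth radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Set
\[
U(x)=\gamma U_*(\gamma x)\beta(\gamma^3x),\qquad S_1=\|\rho*U^2\|_{L^2},\qquad k=S_1^{-1}\rho*U^2.
\]
A direct computation gives
\begin{equation}\label{U}
\begin{gathered}
\|\nabla U\|_{L^2}^2=S^2+O(\gamma^4),\qquad S_1=S+O(\gamma^2),\\
\|\nabla^2U\|_{L^2}+\|\nabla U\|_{L^4}\lesssim\gamma,\qquad\|U\|_{L^2}^2\lesssim\gamma^{-2}\log\ell.
\end{gathered}
\end{equation}
Write $U^y=U(\cdot-y)$ and $k^y=k(\cdot-y)$. The amplitude $Z_y=\langle\xi,k^y\rangle$ is a standard Gaussian, independent of the orthogonal component $\xi-Z_yk^y$. Since $k$ is radial and a fixed fraction of $\int|\hat k|^2$ lies at frequencies of order $\gamma$,
\begin{equation}\label{corr}
1-\E[Z_yZ_{y'}]\gtrsim\min(1,\gamma^2|y-y'|^2),\qquad y,y'\in Q.
\end{equation}

Let $e^h$ be the ground state on $\T'$, now normalized by $\fint h=0$, and let $w=e^{2h}$. Put
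\[
r=\gamma^{-7/8},\qquad\mathsf v=\fint(h-h_r)^2,\qquad\mathsf v_*=\frac{\gamma^2\log(1/\gamma)}{8\pi^2}.
\]

\begin{lemma}\label{typ}
There is a translation-invariant event $\G$ with $\PP(\G)\gtrsim1$ on which
\begin{gather*}
\mathsf v\ge\tfrac67\mathsf v_*,\qquad\fint h^2\lesssim\gamma^2\log\ell,\qquad\|h\|_\infty\le\gamma^{9/10},\qquad E'\le\bar E+R^{-2},\\
\fint Z_y^2\,dy\lesssim1,\qquad\Big|\fint Z_y\,dy\Big|\le\gamma,\qquad\sup_y|Z_y|\le\log\ell.
\end{gather*}
\end{lemma}

\begin{proof}
After rescaling, the operator on $\T'$ is \eqref{H} with mollification scale $(2R)^{-1}$ and with $\lambda$ replaced by $\gamma\sqrt{\log(2R)}\to0$. Thus Section \ref{S4} applies, with $q\equiv1$. Lemma \ref{cov} and (G4) give $\E[\theta^2\mathsf v]=(\frac78+o(1))\mathsf v_*$, while \eqref{mom} gives $\E[\theta^4\mathsf v^2]\lesssim\mathsf v_*^2$. By the Paley--Zygmund inequality, $\PP(\mathsf v\ge\frac67\mathsf v_*)\gtrsim1$.

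We check that the other conditions hold with probability as close to one as we wish, if the implicit constants are large. The bound on $E'$ follows from \eqref{tight}. The field $Z$ is a stationary Gaussian field whose derivatives have bounded variances, and its average has standard deviation $(2R)^{-2}\int k=o(\gamma)$. This gives the bounds on $Z$.

By Corollary \ref{lip} and \eqref{poi}, $\|\theta h(0)\|_{L^q(\PP)}\lesssim_q\gamma\sqrt{\log\ell}$. This bounds $\fint h^2$. For large $q$, it also gives $\|h\|_{L^q(\T')}\le\gamma^{19/20}$ with probability tending to one. With the same probability, $\|\gamma\rho*\xi+E'\|_\infty\le\gamma\log\ell$. Harnack's inequality then shows that $h$ is bounded. The mean value inequality gives
\[
|e^{h(x)}-1|\lesssim\int_{B_1(x)}|e^h-1|+\|\Delta e^h\|_\infty\lesssim\gamma^{19/20}.\qedhere
\]
\end{proof}

\subsection{The second order gain}

Let $\omega$ be the decaying solution of $\Delta\omega=\delta_0-\eta_r$ on $\R^4$. By Newton's theorem, it is supported in $B_r$, and $\|\nabla\omega\|_{L^1}\lesssim r$. The gradient field $\phi=-2\nabla\omega*h$ satisfies
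\begin{equation}\label{phi}
\dv\phi=-2(h-h_r),\qquad\fint|\nabla\phi|^2=4\mathsf v,\qquad\|\phi\|_\infty\lesssim r\|h\|_\infty.
\end{equation}
We use it to correct the optimizer. Define $f^y=U^y+\phi\cdot\nabla U^y$ and
\[
I_y=\int w|\nabla f^y|^2,\qquad J_y=\int w\,(\rho*k^y)(f^y)^2,\qquad
T_y=Z_y+\frac{I_y+\gamma^2}{\gamma J_y}.
\]

Suppose that we change the amplitude from $Z_y$ to some $t\ge T_y$ and keep the orthogonal component. That is, we replace $\xi$ by $\xi+(t-Z_y)k^y$. By \eqref{gs}, the new operator $\tilde H$ satisfies
\[
\langle e^hf^y,(\tilde H-E')e^hf^y\rangle=I_y-\gamma(t-Z_y)J_y\le-\gamma^2.
\]
Let $Q'$ be the concentric cube of side $R/2$. For $y\in Q'$, the function $f^y$ is supported in $Q$. On $\G$, we have $\|e^hf^y\|_{L^2}^2\lesssim\gamma^{-2}\log\ell$. The new Dirichlet eigenvalue is therefore at most
\[
\bar E+R^{-2}-c\gamma^4/\log\ell<\bar E-\ell^{-3}.
\]
Replacing $Z_y$ by an independent standard Gaussian preserves the law of $\xi$. Hence the event $\mathcal W=\{E(Q)<\bar E-\ell^{-3}\}$ satisfies
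\begin{equation}\label{resample}
\PP(\mathcal W,\ Z_y\ge t)\ge\PP(\G,\ T_y\le t)\,\Psi(t),\qquad y\in Q',\ t\in\R.
\end{equation}

To leading order, the amplitude needed for a well is $S/\gamma$. The next lemma shows that, on average, a slightly smaller amplitude suffices.

\begin{lemma}\label{gain}
Let $t_0=\gamma^{-1}S(1-\frac56\mathsf v_*)$. Then $\E[\ind_\G(t_0-T_y)_+]\gtrsim\gamma\log\ell$ for every $y$.
\end{lemma}

\begin{proof}
We work on $\G$ and average over $y\in\T'$. Since $U$ is radial, $\int\partial_iU\partial_jU=\frac14\delta_{ij}\|\nabla U\|_{L^2}^2$, and integrals containing an odd number of derivatives vanish. Thus
\[
\fint I_y\,dy=\frac{\|\nabla U\|_{L^2}^2}4\fint w|\mathrm{Id}+\nabla\phi|^2+\frac{\|\nabla^2U\|_{L^2}^2}4\fint w|\phi|^2.
\]
The last term is $O(\gamma^2r^2\gamma^{9/5})=o(\gamma^2)$. By \eqref{phi},
\[
\tfrac14|\mathrm{Id}+\nabla\phi|^2=1-(h-h_r)+\tfrac14|\nabla\phi|^2.
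\]
We have $w=1+2h+O(h^2)$. Also, $\fint h(h-h_r)\ge\mathsf v$ by Plancherel's theorem, because $0\le\hat\eta\le1$. The cubic errors are $O(\gamma^{27/10})$, and we obtain
\begin{equation}\label{I}
\fint I_y\,dy\le S^2\Big(\fint w-\mathsf v\Big)+O(\gamma^2).
\end{equation}
In the average of $J_y$, the term linear in $\phi$ vanishes by parity and the quadratic term is non-negative. Hence
\begin{equation}\label{J}
\fint J_y\,dy\ge S_1\fint w.
\end{equation}

By \eqref{U} and \eqref{phi},
\[
J_y=S+\int(w-1)(\rho*k^y)(U^y)^2+O(\gamma).
\]
So $J_y=S+o(1)$ uniformly, and $\fint(J_y-S)^2dy\lesssim\gamma^2\log\ell$. With the bounds on $Z$ in Lemma \ref{typ}, this gives $|\fint J_yZ_y\,dy|\lesssim\gamma\sqrt{\log\ell}$. Combining this with \eqref{I}, \eqref{J}, and $\fint w=1+o(1)$, we find
\[
\fint J_y(t_0-T_y)\,dy\ge\frac{S^2}\gamma\Big(\mathsf v-\big(\tfrac56+o(1)\big)\mathsf v_*\Big)-O\big(\gamma\sqrt{\log\ell}\big)\gtrsim\gamma\log\ell.
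\]
Therefore $\fint(t_0-T_y)_+dy\gtrsim\gamma\log\ell$ on $\G$. Take expectations and use stationarity.
\end{proof}

\subsection{Summation over the translations}

\begin{proof}[Proof of Proposition \ref{well}]
Since $\lambda\ge\lambda_c$, we have $S^2/2\gamma^2\le4\ell$. Also, $S^2/8\pi^2=\frac43$. Hence $t_0^2/2\le4\ell-\frac{10}9\log(1/\gamma)+o(1)$, and
\begin{equation}\label{t0}
\Psi(t_0)\gtrsim\gamma\cdot\eps^4\gamma^{-10/9}\sim\eps^4\ell^{1/18}.
\end{equation}
Set $\Lambda=(\log\ell)^2$. The probability $\PP(\G,\ T_y\le t_0)$ does not depend on $y$, and we distinguish two cases according to its size.

\smallskip
\noindent$\bullet$ \textbf{Case 1:} $\PP(\G,\ T_y\le t_0)\ge\Lambda^{-1}$.
Let $y$ run over a grid in $Q'$ with spacing $\log\ell$. If $Z_y$ and $Z_{y'}$ have correlation $\varrho$, then
\[
\PP(Z_y\ge t_0,\ Z_{y'}\ge t_0)\le\Psi\Big(t_0\sqrt{\tfrac2{1+\varrho}}\Big)\le\Psi(t_0)e^{-t_0^2(1-\varrho)/4}.
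\]
By \eqref{corr}, the sum of these probabilities over $y'\ne y$ is at most
\[
C\big(e^{-c\Lambda}+R^4e^{-c\ell}\big)\Psi(t_0)=o(\Lambda^{-1})\Psi(t_0).
\]
Bonferroni's inequality and \eqref{resample} give $\PP(\mathcal W)\gtrsim R^4\Lambda^{-3}\Psi(t_0)$.

\smallskip
\noindent$\bullet$ \textbf{Case 2:} $\PP(\G,\ T_y\le t_0)<\Lambda^{-1}$.
The event $\{t_0-T_y\le\gamma\Lambda\}$ contributes at most $\gamma$ to the expectation in Lemma \ref{gain}. On $\G$, we have $t_0-T_y\le t_0+\log\ell\lesssim\gamma^{-1}$. It follows that $\PP(\G,\ T_y\le t_0-\gamma\Lambda)\gtrsim\gamma^2$. A single point $y$ in \eqref{resample} now gives
\[
\PP(\mathcal W)\gtrsim\gamma^2\Psi(t_0-\gamma\Lambda)\ge\gamma^2e^{c\Lambda}\Psi(t_0)\ge R^4\Psi(t_0).
\]

In both cases, the proposition follows from \eqref{t0}.
\end{proof}

\subsection{Proof of Theorem \ref{THM2}}

We return to the torus of side $\eps^{-1}$. Let $Q^*$ be any cube of side at most $10\ell^4$. The eigenvalue $E(Q^*)$ is an affine function of the mean of $\xi$ over the unit neighborhood of $Q^*$. Conditioning on the orthogonal component, we see that $E(Q^*)$ has a density bounded by $\ell^C$.

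Choose $t_1$ such that
\[
\PP(E(Q)<\bar E-t_1)=\ell^{1/20}(\eps R)^4.
\]
Proposition \ref{well} says that $t_1\ge\ell^{-3}$. By (G3), the function $t\mapsto\Psi^{-1}(\PP(E(Q)<\bar E-t))$ is concave. It is non-negative at $0$ and equals $(1+o(1))\sqrt{8\ell}$ at $t_1$. Therefore
\begin{equation}\label{deep}
\PP\big(E(Q)<\bar E-\tfrac9{10}t_1\big)\le\eps^3.
\end{equation}

Cover the torus by cubes of side $R$, centered on a grid with spacing between $R/4$ and $R/2$. A fixed fraction of these cubes have mutually independent eigenvalues. Hence $E_0\le\bar E-t_1$ with probability tending to one.

Call a cube \emph{deep} if the event in \eqref{deep} occurs for it. By independence and a union bound, with probability tending to one no two deep cubes are at a distance between $2$ and $100\ell^4$. The deep cubes then form clusters of diameter $O(R)$ that are at least $100\ell^4$ apart.

The IMS localization formula for this cover has error $O(R^{-2})=o(t_1)$. Thus
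\begin{equation}\label{ims}
\langle u,(H-E_0)u\rangle\ge c\ell^{-3}\|u\|_{L^2}^2\quad\text{if $u$ vanishes on the deep cubes}.
\end{equation}
For Lipschitz $\varphi$, we have
\begin{equation}\label{agm}
\langle\varphi\psi,(H-E_0)\varphi\psi\rangle=\int|\nabla\varphi|^2\psi^2.
\end{equation}
Let $\mathsf d$ be the distance to the union of the deep cubes, and take $\varphi=\exp(c'\ell^{-3/2}\mathsf d)-1$ with $c'$ small. Then \eqref{ims} and \eqref{agm} give $\|\varphi\psi\|_{L^2}\lesssim1$, and so
\begin{equation}\label{decay}
\int_{\{\mathsf d\ge\ell^4\}}\psi^2\lesssim e^{-c\ell^{5/2}}.
\end{equation}

Suppose that the $\ell^4$-neighborhood of a cluster carries mass at least $e^{-2\ell^2}$. Let $Q^*$ be a cube of side $10\ell^4$ centered at a grid point of this cluster. In \eqref{agm}, take a cutoff equal to $1$ on that neighborhood and supported within distance $2\ell^4$ of the cluster. By \eqref{decay},
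\[
E_0\le E(Q^*)\le E_0+e^{-\ell^2}.
\]
Two such clusters would give two cubes at distance greater than $2$ whose eigenvalues differ by at most $e^{-\ell^2}$. By independence, the density bound, and a union bound over pairs of grid points, this has probability $O(\eps^{-8}\ell^Ce^{-\ell^2})$. Thus, with probability tending to one, there is exactly one such cluster. The mass outside its neighborhood is at most $\eps^{-4}e^{-2\ell^2}+Ce^{-c\ell^{5/2}}\le e^{-\ell^2}$. This proves the first assertion.

For the second, we return to the original units. Let $\|f\|_{L^2}=1$ and $u=(H-E_0+1)^{-1}f$. Then $\|u\|_{L^2}\le1$ and $\langle u,(H-E_0)u\rangle\le1$. Let $\mathcal N$ be the $\eps R$-neighborhood of the deep cubes. Choose $\varphi,\tilde\varphi$ with $\varphi^2+\tilde\varphi^2=1$ and gradients $O((\eps R)^{-1})$, such that $\varphi=0$ on the deep cubes and $\varphi=1$ outside $\mathcal N$. The IMS formula, $H\ge E_0$, and \eqref{ims} give
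\[
c\ell^{-3}\|\varphi u\|_{L^2}^2\le\eps^2+C\ell^{-4}.
\]
So $\|u\|_{L^2(\mathcal N^c)}\to0$. By \eqref{deep}, $\E|\mathcal N|\lesssim\eps^3$, so $\|f\|_{L^2(\mathcal N)}\to0$ in probability. We conclude that $\|u\|_{L^2}^2\le\langle f,u\rangle\to0$ in probability. \qed

\end{document}
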